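\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\Sorb}{\mathcal S_{\rm orb}}
\newcommand{\Rorb}{\mathcal R_{\rm orb}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bab}{\bar{\mathbf a}}
\newcommand{\bj}{\mathbf j}
\newcommand{\be}{\mathbf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
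\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Codimension five regularity via harmonic spinors]{Codimension five regularity of spin Einstein limits\\ via harmonic spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang and Ozuch asked whether a noncollapsed limit of Einstein $n$-manifolds is an orbifold outside a set of codimension five. For limits of spin Einstein manifolds we prove that
\begin{itemize}
\item in every dimension, the region where the volume density exceeds $1/3$ is a real-analytic orbifold outside a relatively closed set of Hausdorff dimension at most $n-5$, and this bound is sharp;
\item the singularity $\RR^{n-4}\times\RR^4/\ZZ_2$ satisfies strong unique continuation: a limit which has this orbifold singularity to infinite order at a point is an orbifold near that point;
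\item in dimension five, every point with a tangent cone $\RR\times\RR^4/\ZZ_2$ is an orbifold point.
\end{itemize}
No complex structure, special holonomy or stability is assumed. The proofs use a frequency function for the size of the bubbles, built from conserved Dirac currents. Its monotonicity follows from a one-sided estimate which requires no classification of the singularities of higher codimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An \emph{Einstein limit} is a pointed Gromov--Hausdorff limit $X$ of complete $n$-manifolds $(M_i,g_i,p_i)$ with
\begin{equation}
\Ric(g_i)=\Lambda_ig_i,\qquad |\Lambda_i|\le n-1,\qquad \Vol B_1(p_i)\ge v_0>0 .
\end{equation}
We call it a \emph{spin} Einstein limit if the $M_i$ are spin. For $n=4$ an Einstein limit is an orbifold \cite{And89,BKN,Tia}. For $n\ge5$, cones over Einstein $4$-manifolds give non-orbifold singularities in codimension five. The codimension-$5$ conjecture of Huang and Ozuch \cite{HO} predicts that they never occur in lower codimension. We prove this in all dimensions for spin limits, at singularities of order two.

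\subsection{Background}

\subsubsection{The top stratum}
Let $\vartheta(p)\in(0,1]$ be the volume density at $p\in X$. It is lower semicontinuous. By Cheeger--Colding \cite{CC97} and Cheeger--Naber \cite{CN15}, every point outside a set of dimension at most $n-5$ has a tangent cone $\RR^{n-4}\times\RR^4/\Gamma$, with $\Gamma$ acting freely on $\mathbb S^3$. At such a point $\vartheta=1/|\Gamma|$. By Jiang--Naber \cite{JN}, the singular set is $(n-4)$-rectifiable.

Let $\Rorb$ be the open set of points near which $X$ is a smooth, hence real-analytic, Einstein orbifold modeled on some $\RR^{n-4}\times\RR^4/\Gamma$. Put $\Sorb=X\setminus\Rorb$. The tangent cone does not decide whether a point lies in $\Rorb$: there are Calabi--Yau metrics with an isolated singularity and tangent cone $\mathbb C\times\mathbb C^2/\ZZ_2$ \cite{Sze}. In these examples the singular plane of the cone is replaced by Eguchi--Hanson bubbles whose size vanishes only at the origin. The conjecture is therefore a unique continuation problem for the size of the bubbles.

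\subsubsection{Orbifold regularity}
For polarized K\"ahler--Einstein limits, orbifold regularity follows from the algebraic structure found by Donaldson--Sun \cite{DS} and from the work of Li--Tian \cite{LT}. See also Cheeger--Tian \cite{CT} for degenerations with special holonomy. For $n=5$ and no further assumption, Huang and Ozuch \cite{HO} place $\Sorb$ in a countable union of points and nowhere dense subsets of Lipschitz curves. Their result leaves open whether $\Sorb$ has zero length, and it rests on an isolation theorem specific to four-dimensional links.

\subsection{Main results}

\subsubsection{Codimension five}

\begin{theorem}[Codimension five]\label{t:main}
Let $X$ be a spin Einstein limit of dimension $n\ge5$. Then
\[
\dim_{\mathcal H}\big(\Sorb\cap\{\vartheta>1/3\}\big)\le n-5 .
\]
\end{theorem}

The Bishop--Gromov inequality turns this into global statements.

\begin{corollary}
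The codimension-$5$ conjecture holds for limits of closed spin $n$-manifolds with $\Ric=(n-1)g$ and volume at least $v_0>\frac13\Vol(\mathbb S^n)$. It also holds for the tangent cones at infinity of complete spin Ricci-flat manifolds with asymptotic volume ratio greater than $1/3$.
\end{corollary}

\begin{remark}
The bound is attained. B\"ohm's Einstein metrics on $\mathbb S^5$ \cite{Boh} converge to the suspension of $\mathbb S^2\times\mathbb S^2$, whose tips have density $2/3$. The cone at a tip is also the blow-down of B\"ohm's Ricci-flat metric on $\RR^3\times\mathbb S^2$, and one can multiply by $\RR^{n-5}$.
\end{remark}

\subsubsection{Unique continuation}

\begin{theorem}[Strong unique continuation]\label{t:uc}
Let $X$ be a spin Einstein limit and $p\in X$. Let $o$ be a point of type $\RR^{n-4}\times\RR^4/\ZZ_2$ in some smooth Riemannian orbifold. If the pointed Gromov--Hausdorff distances satisfy
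\[
\liminf_{r\to0}\,r^{-m}\,d_{GH}\big(B_r(p),B_r(o)\big)=0\qquad\text{for every }m,
\]
then $p\in\Rorb$.
\end{theorem}

Huang and Ozuch also ask whether a five-dimensional limit can have an isolated singular point whose tangent cone splits a line. For spin limits and $\Gamma=\ZZ_2$ it cannot.

\begin{theorem}[Dimension five]\label{t:five}
Let $X$ be a five-dimensional spin Einstein limit. If one tangent cone at $p$ is $\RR\times\RR^4/\ZZ_2$, then $p\in\Rorb$.
\end{theorem}

\subsection{Questions and conjectures}
These results do not settle the full conjecture. The spin structure is used throughout. The restriction $|\Gamma|=2$ is used through the fact that an ALE bubble of order two has no singular points, so that there are no bubble trees.

\begin{question}
Can the spin hypothesis be removed? Yan \cite{Yan} has shown that the Eguchi--Hanson space is the only bubble of order two, even without it.
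\end{question}

\begin{question}
Does Theorem \ref{t:signed} below extend to all cones $\RR^{n-4}\times\RR^4/\Gamma$ which carry a parallel spinor?
\end{question}

\subsection{Strategy and organization}
Put $k=n-4$. In the adiabatic picture familiar from special holonomy \cite{Don,JK}, the bubble over $x\in\RR^k$ is an Eguchi--Hanson space with period $\zeta(x)\in\RR^3/\pm1$, and $\zeta$ is harmonic. The quantities
\[
v=|\zeta|^2,\qquad \bj=\zeta\cdot\nabla\zeta,\qquad \be=\nabla\zeta\otimes\nabla\zeta,\qquad \mu=|\nabla\zeta|^2
\]
then satisfy, for unit vectors $\xi$,
\begin{equation}\label{e:model}
\dv(2\be-\mu g)=0,\qquad \dv\bj=\mu-\tfrac12W,\qquad \nabla v=2\bj,\qquad \bj(\xi)^2\le v\,\be(\xi,\xi),
\end{equation}
where $W:=\mu-\tr\be$ vanishes. In general no such fibration exists, because singularities of higher codimension may be scattered along $\RR^k$.

\noindent\textbf{The effective system.} In Section \ref{s:prelim} we approximate the manifold by a smooth orbifold, which plays the role of Almgren's center manifold \cite{Alm}. In Section \ref{s:system} we define $v,\bj,\be,\mu$ as push-forwards of quadratic expressions in harmonic spinors, and prove \eqref{e:model} up to small errors. No fibration is needed. The measure $\mu$ is Witten's energy \cite{Wit}, used on ALE spaces by Nakajima \cite{Nak}. The measure $v$ is a spinorial analogue of the renormalized volume of Biquard--Hein \cite{BH}.

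\noindent\textbf{The sign of $W$.} There is no reason for $W$ to be small. In Section \ref{s:signed} we prove that $W\le0$ on average, up to a summable error.

\noindent\textbf{Frequency.} This sign is enough for a frequency argument. Section \ref{s:uc} proves a doubling inequality for the size of the bubbles, and Section \ref{s:dim} the dimension bound.

The scheme is parallel to the recent regularity theory of stationary varifolds \cite{OA1,OA2}; see also Hirsch--Spolaor \cite{HS}. There too a one-sided comparison, between mass and tilt, drives a frequency argument for a system of measures. We borrow the term \emph{signed excess} from \cite{OA1}. We use neither those results nor the isolation theorem of \cite{HO}.

\part{An effective system for the bubbles}

\section{Preliminaries on necks and their smoothing}\label{s:prelim}

\subsection{Conventions}
Let $\cC=\RR^k\times\RR^4/\ZZ_2$, with \emph{axis} $\RR^k\times\{0\}$. We write $\cV_z(s)$ for the Bishop--Gromov volume ratio of $B_s(z)$. Implicit constants depend only on $n$ unless we say otherwise, and sums over scales are dyadic.

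We use volume convergence \cite{Col} and $\varepsilon$-regularity \cite{And90}. From \cite{CC96,CC97} we use the splitting and cone theorems, the segment inequality, cutoff functions with bounded gradient and Laplacian, and the fact that an Einstein limit is the completion of its regular set. By \cite{CN15}, if an Einstein limit is a product $\RR^k\times Y$, then the singular points of $Y$ have tangent cones $\RR^4/\Gamma$, so their density is at most $1/2$.

\emph{We assume from now on that $k\ge3$.} To reduce to this case, multiply $M_i$ by the simply connected surface of curvature $\Lambda_i$. This adds two to the dimension and at least two to $\dim_{\mathcal H}\Sorb$, since a local factor of an orbifold is an orbifold.

\subsection{The size of the bubbles}
Let $M$ be a complete spin manifold with $\Ric=\Lambda g$. We fix a small $\varepsilon=\varepsilon(n)$.

\begin{definition}
The pair $(z,s)$ is \emph{$\delta$-cylindrical} if $s^2|\Lambda|\le\delta^4$ and the pointed ball $B_{s/\delta}(z)$ is $\delta s$-close to a ball of $\cC$ centered on the axis. We call $s$ a \emph{bubble scale} at $z$ if $\cV_z(s)\le3/5$ and no pair $(z',s)$ with $z'\in B_{2s}(z)$ is $\varepsilon$-cylindrical.

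Let $a(z)$ be the supremum of the bubble scales $s\le1$ at $z$. Let $\ba(p,r)$ be the supremum of the bubble scales $s\le r$ at points of $B_r(p)$. Empty suprema are zero. Put $\bab(p,r)=\ba(p,r)/r$.
\end{definition}

For $p\in X$ we fix $p_i\to p$ and define $\ba(p,r)$ as the limit of $\ba(p_i,r)$ along a fixed nonprincipal ultrafilter. Each argument below involves finitely many scales at a time, and is carried out on $M=M_i$ for a set of indices in the ultrafilter.

A point of $\cC$ with $\cV_z(s)<1$ lies within $s$ of the axis. Hence $\bab(p_j,r_j)\to0$ whenever the rescaled spaces converge to $\cC$.

\subsection{Smoothing the neck}

\begin{definition}\label{d:adm}
Let $p\in M$, $0<r_1\le1$ and $r=\max\{r_1,\dist(p,\cdot)\}$. Let $\lambda,\beta$ be positive functions on $B_{20}(p)$, and put
\[
\alpha=\beta/\lambda,\qquad L=\log(1/\alpha).
\]
These data are \emph{admissible} if $\cV_p(\beta(p))\le3/5$,
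\[
\lambda\le\varepsilon r,\qquad|\nabla\lambda|\le\varepsilon,\qquad\lambda|\nabla\log\beta|\le\varepsilon,\qquad a\le\beta,
\]
and there are numbers $\omega_0(s)$, for dyadic $s$, such that
\begin{equation}\label{e:adm}
\alpha^{1/100}(r/\lambda)^{10n}\le\omega_0(s)\ \text{ where }s/2\le r\le2s,\qquad\sum_s\omega_0(s)\le\delta_0 .
\end{equation}
\end{definition}

Thus $\beta$ bounds the size of the bubbles and is nearly constant at scale $\lambda$. We also need a sharper bound. Let $n_0=n_0(n)$ be a large integer, fixed in Section \ref{ss:proofsigned}. Implicit constants will not depend on it, and $\delta_0=\delta_0(n)$ is chosen after it. Set
\begin{equation}\label{e:b}
b(z)=\max\Big\{\beta(z)L(z)^{-n_0},\ \sup_{z'}\big(a(z')-L(z')^{-200n_0}\dist(z,z')\big)\Big\}.
\end{equation}
Then $a\le b\lesssim\beta$. Let $b_s=\sup_{B_s(z)}b$. We have $b_s\approx b$ for $s\lesssim bL^{200n_0}$, and therefore
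\begin{equation}\label{e:bs}
b_s\lesssim b\,(s/b)^{1/200}\qquad(b\le s\le\lambda).
\end{equation}

\begin{proposition}\label{p:smooth}
For admissible data there is a spin orbifold $(M_o,g_o)$, singular along a totally geodesic $k$-manifold $\Sigma$ with isotropy $\pm1$, with the following properties. Let $d$ be the distance to $\Sigma$.
\begin{enumerate}
\item The ball $B_8(p)$ is the union of a \emph{neck}, identified with the corresponding part of $\{d>Cb\}\subset M_o$, and a \emph{core}, which lies within $O(b)$ of the boundary of the neck. We extend $d$ to the core so that $d\approx b$ there.
\item On the part of the neck where $d\le\lambda$, and for $j\le20$,
\begin{equation}\label{e:varpi}
d^j|\nabla^j(g-g_o)|\lesssim\varpi:=\min\big\{(b/d)^{1.98},(\beta/d)^{1.99}\big\}.
\end{equation}
Where $d\ge\lambda$ we have $|g-g_o|\lesssim\alpha^{1.99}$. Throughout $\{r\le8\}$ we have $\lambda^{2+j}|\nabla^j(\Ric_o-\Lambda g_o)|\lesssim\alpha^{1.99}$.
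\item For $r\le7$ and $j\le10$ we have $r^{2+j}|\nabla^j\Rm_o|\lesssim\omega(r)$, where
\[
\omega(s)=\delta's^{1/2}+\sum_{s'}\min\{s/s',s'/s\}^{1/2}\omega_0(s') .
\]
Here $\delta'\le1$. If $(p,1)$ is $\delta$-cylindrical, then $\delta'\to0$ as $\delta+\sum\omega_0\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $o(1)$ denotes a quantity which tends to zero with $\varepsilon$.

\emph{Step 1: filling the core.} Let $\mathcal A=\{z:\cV_z(b(z))\le3/5\}$. Since $b\ge a$, every $z\in\mathcal A$ lies within $2s$ of an $\varepsilon$-cylindrical point at each scale $s\in(b(z),1]$. Conversely, a point on the axis of a cylindrical ball of scale $s$ has volume ratio at most $3/5$ at a scale $o(1)s$. Iterating, we find a point of $\mathcal A$ within $o(1)s+Cb$ of it. So $\mathcal A$ is a Reifenberg set down to scale $b$, and away from $\mathcal A$ the metric is smoothly $o(1)$-close to that of $\cC$.

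Cover $\mathcal A$, with bounded multiplicity, by cylindrical balls of radius comparable to $b$. The transition maps between their outer parts are $o(1)$-close to isometries of $\cC$, and these extend across the axis. We may therefore replace the balls by the model balls, one disjoint subfamily at a time, interpolating on the overlaps. This is a version of the gluing in \cite{DS,HO}. For $r\ge10$ we first replace $b$ by $\max\{b,c(r-10)^2\}$, and near $r=15$ we glue to $\cC$.

We obtain a complete orbifold metric $\hat g$, equal to $g$ on the neck, with $d^{2+j}|\nabla^j\Rm|=o(1)$. Distances are distorted by $o(1)b$ on balls of radius $b$. Hence every ball of $\hat g$, after rescaling, is $o(1)$-close to a ball of $\cC$. The spin structure of the neck extends over $\Sigma$, because both lifts of $-1\in SO(4)$ have order two.

\emph{Step 2: Ricci flow.} Solve $\partial_tg_t=-2\mathcal T$ from $\hat g$, where $\mathcal T=\Ric-\Lambda g_t$. Fix a small $\varepsilon_1(n)$. Suppose that up to some time $t\le1$ we have $|\Rm|\le\varepsilon_1/(t+d^2)$ and $\frac12\hat g\le g_t\le2\hat g$. Then $|\mathcal T|$ is a subsolution of the heat equation with potential $C\varepsilon_1/(t+d^2)$.

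Split the initial value of $|\mathcal T|$ into pieces of size $o(1)b^{-2}$, supported in balls of radius $O(b)$ along $\Sigma$. To each piece apply Davies' Gaussian upper bound. For $t\le b^2$ the potential is absorbed by Hardy's inequality, and afterwards it costs a factor $(t/b^2)^{C\varepsilon_1}$. Summing the pieces gives
\begin{equation}\label{e:heat}
|\mathcal T|(z,t)\le o(1)\sum_{s\ge\max(d,\sqrt t)}e^{-cs^2/(t+b^2)}\,s^{-2}(b_s/s)^{1.995}.
\end{equation}
By \eqref{e:adm} and \eqref{e:bs}, $\sum_{s\ge d}b_s/s\lesssim1$. Therefore $\int|\mathcal T|\,dt=o(1)$, and $g_t$ is $o(1)$-close to $\hat g$. Shi's estimates and closeness to $\cC$ then improve the curvature bound to $o(1)/(t+d^2)$. So the flow exists until $t=1$ and satisfies \eqref{e:heat}, with the corresponding derivative bounds.

Put $g_o=g_{t(z)}$, where $t(z)\approx(\lambda/L)^2$ is smooth at scale $\lambda$. The terms of \eqref{e:heat} with $s\ge\lambda$ carry a factor $e^{-cL^2}$. Integrating \eqref{e:heat} and using \eqref{e:bs} gives (2).

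\emph{Step 3: curvature.} By (2) and \eqref{e:adm}, $\Ric_o-\Lambda g_o$ and its derivatives are $O(\omega_0)$ at scale $r$. All balls are close to balls of $\cC$, so the usual point-picking argument gives $r^2|\Rm_o|=o(1)$. Thus
\[
\Delta|\Rm_o|\ge-o(1)r^{-2}|\Rm_o|-C\omega_0r^{-4}.
\]
The Green function is $O(\dist^{2-n})$, so the first term can be absorbed for weights between $r^{-3/2}$ and $r^{-5/2}$. This proves (3), with $\delta'$ the maximum of $|\Rm_o|$ on $\{1\le r\le8\}$.
\end{proof}

It follows from (3) and the Riccati equation that the distance $\varrho$ in $\Sigma$ from a point within $O(b)$ of $p$ satisfies
\begin{equation}\label{e:hess}
|\nabla^2(\varrho^2/2)-g_o|\lesssim\omega(r).
\end{equation}
There is no cut locus in the region considered, since $\Sigma$ is smoothly close to Euclidean space at each scale $r$. We also record that, for $d(z)\le s\le\lambda$ and $z'\in B_s(z)$,
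\begin{equation}\label{e:slow}
\varpi(z')\lesssim\varpi(z)\,(d(z)/s)^{1.98}\,(s/d(z'))^{1.99}.
\end{equation}
Indeed, $b$ is essentially constant up to distance $bL^{200n_0}$, and beyond this distance the second term in \eqref{e:varpi} is the smaller one.

\begin{corollary}\label{c:smooth}
Let $p\in X$ with $\vartheta(p)=1/2$, and suppose $\ba=\ba(p,r)\le cr$.
\begin{enumerate}
\item If $\ba=0$, then $p\in\Rorb$.
\item For each $\delta>0$ there is $C_\delta$ with the following property. If $z\in B_{cr}(p)$, $C_\delta\ba\le s\le r/C_\delta$ and $\cV_z(s)\le2/3$, then some $(z',s)$ with $z'\in B_{3s/2}(z)$ is $\delta$-cylindrical.
\item For $s\le cr$ we have $\cV_p(s)\ge\frac12-C(\ba/s)^{1/2}-C(s/r)^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition \ref{p:smooth} at scale $r/20$, with $r_1=1$ and constant $\lambda,\beta$. The orbifolds have uniformly bounded geometry. If $\ba=0$, we can let $\beta\to0$ as $i\to\infty$, and they converge to an Einstein orbifold with the same regular part as $X$. This proves (1). The same argument after rescaling by $1/s$ proves (2). For (3), compute the volume of the part of the ball lying in the neck using \eqref{e:varpi}.
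\end{proof}

\section{Harmonic spinors and the effective system}\label{s:system}

We fix admissible data.

\subsection{A Dirac system}
Let $\mathrm{Cl}_n$ be the real Clifford algebra, with generators $\gamma_a$ satisfying $\gamma_a^2=-1$. The isotropy group acts on spinors by $\pm\gamma_{k+1}\cdots\gamma_n$. Let $\pi$ be the multiple of $1\pm\gamma_{k+1}\cdots\gamma_n$ of unit length. It commutes with $\gamma_1,\dots,\gamma_k$ and with $\mathrm{Spin}(k)\cdot\mathrm{Spin}(4)$.

For a map $u$ from a spin manifold to $\Sigma$, let $\mathbb S_u$ be the bundle with fiber $\mathrm{Cl}_n\pi$ on which the spin frames of the manifold act on the left, and the pulled-back adapted spin frames along $\Sigma$ act on the right. It is a twisted spinor bundle, with Dirac operator $D$. A local orthonormal frame of $T\Sigma$ acts on it by right multiplication by $\gamma_1,\dots,\gamma_k$. Let $\theta^i$ be the components of $du$ in this frame, and define symmetric endomorphisms
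\[
J_i\xi=-\theta^i\xi\gamma_i,\qquad J=\sum_iJ_i,\qquad\cN=\tfrac14(k+2-J).
\]
For an even section $\psi$ and an odd section $\eta$, define a spinor-valued $1$-form by
\[
\widehat\Theta_a=\tfrac14\Big(e_a\psi-\nabla_a\eta-\sum_i\theta^i(e_a)\psi\gamma_i\Big).
\]
Suppose that $D\psi=f$ and $D\eta=(J-n)\psi+f'$. We have $D(e_a\psi)=-e_af-2\nabla_a\psi$, and $\nabla du$ is symmetric. Hence
\begin{equation}\label{e:exact}
\begin{aligned}
D\nabla_a\psi&=\nabla_af+\mathcal R_a\psi,\\
4\big(D\widehat\Theta_a-\cN\nabla_a\psi\big)&=-e_af-\textstyle\sum_i\theta^i(e_a)f\gamma_i-\nabla_af'-\mathcal R_a\eta .
\end{aligned}
\end{equation}
The commutator $\mathcal R_a=[D,\nabla_a]$ involves only the Ricci tensor and the pulled-back twisting curvature. Neither the full curvature tensor nor $\nabla du$ appears. This is why \eqref{e:exact} can be used in the core.

On $M_o$, let $x$ be the projection to $\Sigma$. Let $\psi_o$ equal $\pi$ on $\Sigma$ and be parallel along normal geodesics, and let $\eta_o=\nabla(d^2/2)\cdot\psi_o$. These sections are invariant under the isotropy group. They define $\widehat\Theta_o,f_o,f_o'$, which vanish if $g_o$ is flat. Since $\Sigma$ is totally geodesic, $\nabla\psi_o$ and $f_o$ vanish to first order on $\Sigma$, and $\widehat\Theta_o$ and $f_o'$ vanish to second order. The coefficients are bounded by the curvature of $g_o$.

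On the neck we identify the spinor bundles of $g$ and $g_o$ in the usual way, and twistings by nearby maps by parallel transport. Let $\chi$ be a cutoff at scale $b$ which vanishes near the core.

\begin{lemma}\label{l:fields}
On $\{d\le\lambda/2\}\cap B_6(p)$ there are $u,\psi,\eta$ with
\[
D\psi=\chi f_o,\qquad D\eta=(J-n)\psi+\chi f_o',\qquad|\Delta u|\lesssim d/\lambda^2,\qquad|du|+|\psi|+|\eta|/d\lesssim1 .
\]
On the neck, $\dist(u,x)/d+|\psi-\psi_o|+|\eta-\eta_o|/d\lesssim\varpi$, with the corresponding derivative bounds.
\end{lemma}

\begin{proof}
The Dirichlet Green function of the tube $\{d<\lambda\}\cap B_7(p)$ is $O(\dist^{2-n})$, and it decays exponentially along the tube at scale $\lambda$. By Kato's inequality the same holds for connection Laplacians and for $D^2$. By \eqref{e:slow}, a source $O(\varpi d^{j-2})$ gives a solution $O(\varpi d^j)$ for $j=0,1$.

Using cutoff functions with bounded Laplacian, extend $x$ to a map $\bar x$ with $|d\bar x|+b|\Delta\bar x|\lesssim1$ on the core. Solve $\Delta\xi=\chi\Delta_ox-\Delta\bar x=O(\varpi/d)$ for a section $\xi$ of $\bar x^*T\Sigma$, and put $u=\exp_{\bar x}\xi$. The gradient estimate for Poisson's equation needs only a Ricci bound, so it applies in the core.

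Next solve $D^2\xi=\chi f_o-D(\chi\psi_o)=O(\varpi/d)$ for an odd section $\xi$, and put $\psi=\chi\psi_o+D\xi$. We have $D\xi=O(\varpi)$ where $d\approx\lambda$, and $D^2(D\xi)=O(\varpi/d^2)$. Hence $D\xi=O(\varpi)$ everywhere. Caccioppoli's inequality gives $\fint_{B_s}|\nabla\psi|^2\lesssim s^{-2}$ on all small balls.

The section $\eta$ is obtained in the same way. In the core $|D^2\eta|\lesssim|\nabla\psi|+b/\lambda^2$, which is harmless by the last estimate.
\end{proof}

\emph{For the rest of this section and in Section \ref{s:signed} we work near one point of $\Sigma\cap B_5$, and rescale so that $\lambda=100$ there.} We treat $\alpha\approx\beta$ and $L$ as constants, and we enlarge balls by fixed factors without comment. Let $K$ be $\alpha^{1/100}$ plus the local $C^{10}$ norm of $\Rm_o$. In the original units,
\begin{equation}\label{e:K}
K\lesssim(\lambda/r)^2\omega(r).
\end{equation}
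Define
\[
\Psi=\nabla\psi-\chi\nabla\psi_o,\qquad\Theta=\widehat\Theta-\chi\widehat\Theta_o .
\]
Subtracting the two versions of \eqref{e:exact} gives
\begin{equation}\label{e:dirac}
|D\Psi|+d^{-1}|D\Theta-\cN\Psi|\lesssim K\varpi+\alpha^{1.99}.
\end{equation}
Put $\rho=\alpha^{1/4}$. The right-hand side is $O(\varpi)$ everywhere, and $O(K\varpi)$ where $d\le2\rho$. We will combine \eqref{e:dirac} with the identity
\begin{equation}\label{e:current}
\sum_c\nabla_c\langle e_c\xi,\xi'\rangle=\langle D\xi,\xi'\rangle-\langle\xi,D\xi'\rangle .
\end{equation}

\subsection{Estimates near the core and in the neck}
Write $\|\xi\|_s^2=s^{-k}\int_{B_s(z)}|\xi|^2$. Put $s_0=\alpha^{1/2}$. On a ball of radius $Cs_0$ centered in the core, express $u$ in normal coordinates of $\Sigma$ and let $u'$ be its harmonic replacement. Then $|du-du'|\lesssim\alpha$. Set
\[
A=\nabla^2u',\qquad U=\min\Big\{1,\ \alpha^{0.99}+\int_{B_{Cs_0}}\dist(\cdot,z')^{2-n}|\Psi|^2(z')\,dz'\Big\}.
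\]

\begin{lemma}\label{l:fine}
The operator norm of $du$ is at most $1+C\alpha^{1/2}$ where $d\le2\rho$, and $\cN\ge1/3$ everywhere. On $B_{s_0}$,
\begin{equation}\label{e:U}
\big||\psi|^2-1\big|+|\langle\theta^i,\theta^j\rangle-\delta_{ij}|+|\theta^i\psi-\psi\gamma_i|^2\lesssim U,
\end{equation}
and
\begin{equation}\label{e:A}
\begin{aligned}
\|A\|_s^2&\lesssim\sum_{s\le s'\le Cs_0}(s/s')^2\|\Psi\|_{s'}^2+s^2\alpha^{1.98},\\
\fint_{B_s}U&\lesssim\sum_{s\le s'\le Cs_0}s'^{-2}\|\Psi\|_{s'}^2+\alpha^{0.99}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $\xi$, the function $|d(\xi\cdot u')|^2-1$ has Laplacian at least $-C$, and its mean absolute value on $B_{Cs_0}$ is $O(\alpha^{0.99})$. The mean value inequality bounds $du$ where $d\le s_0$. Elsewhere use Lemma \ref{l:fields}. The bound on $\cN$ follows.

Let $V^i$ be the $1$-form $V^i(e_a)=\langle e_a\psi,\psi\gamma_i\rangle$. We have $\nabla^*\nabla\psi=O(1)$ and $\nabla^*\nabla du'=O(1)$. So each of
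\[
|\psi|^2-1,\qquad\langle V^i,V^j\rangle-\delta_{ij},\qquad du'^i-V^i
\]
has Laplacian $O(|\Psi|^2+1)$. Each is bounded and has mean absolute value $O(\alpha^{0.99})$. Hence each is $O(U)$, and \eqref{e:U} follows by expanding the square.

The second line of \eqref{e:A} is Fubini's theorem. For the first, test the equation of $du'$ against a cutoff times $du'-V$. This gives $\|A\|_s\lesssim\|\nabla V\|_{2s}+s^{-1}\|U\|_{2s}+s^3$. Now use $|\nabla V|\lesssim|\Psi|+s_0$, and bound $U^2$ by $C\alpha^{1.98}$ plus $C$ times the integral in its definition.
\end{proof}

\begin{lemma}\label{l:decay}
Let $m_s=\|\Theta\|_s+s\|\Psi\|_s$. On the neck,
\begin{align}
|\Psi|&\lesssim\sum_{d\le s\le1}(b/s)^{0.9}s^{-2}\|\Psi\|_s+d\varpi,\label{e:decPsi}\\
|\Theta|+d|\Psi|&\lesssim\sum_{d\le s\le1}(b/s)^{0.9}s^{-2}m_s+\alpha^{1.99}\lesssim(b/d)^{2.8}+\alpha^{1.99}.\label{e:decTheta}
\end{align}
The terms with $s\gtrsim\rho$ are $O(\alpha^{1.99}/\rho)$ in \eqref{e:decPsi} and $O(\alpha^{1.99})$ in \eqref{e:decTheta}.
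\end{lemma}

\begin{proof}
We have $|\Theta|\lesssim\varpi$ on the neck, and $\fint|\Theta|^2\lesssim1$ on core balls of radius $b$. Apply \eqref{e:current} to $(\Theta,\Psi)$ with a cutoff, and use $\cN\ge1/3$. This gives
\begin{equation}\label{e:cacc}
s\|\Psi\|_s\lesssim\|\Theta\|_{2s}+s^2\|\varpi\|_{2s},\qquad m_s\lesssim s^2\min\{(b/s)^{1.98},(\alpha/s)^{1.99}\}\qquad(s\ge d).
\end{equation}

Regard $\chi\Psi$ as a section on the local double cover of $M_o$. It satisfies
\[
|D_o(\chi\Psi)|\lesssim\varpi\big(|\nabla\Psi|+|\Psi|/d+1\big).
\]
The fundamental solution of $D_o$ is $O(\dist^{1-n})$. Interior estimates bound $d|\nabla\Psi|$ by $d\varpi$ plus the local $L^2$ mean of $\Psi$. Also $\|\varpi/d\|_s\lesssim b_s$. By Cauchy--Schwarz, the first two source terms at distance $s$ contribute at most $Cb_ss^{-3}\|\Psi\|_{2s}$. The last source term and the outer boundary contribute $O(d\varpi)$. With \eqref{e:bs} this proves \eqref{e:decPsi}.

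The same argument applies to $\Theta$, with the additional source $|\Psi|$. Averaging the estimate just proved over $B_s$ gives
\[
s\fint_{B_s}\chi|\Psi|\lesssim\sum_{s'\ge s}(s/s')(b/s')^{0.9}s'^{-2}m_{s'}+s^{0.01}\alpha^{1.99}.
\]
Summing over $s$ proves the first inequality in \eqref{e:decTheta}. The remaining assertions follow from \eqref{e:cacc}.
\end{proof}

\subsection{The effective system}
For a function $f$ on $M$, let $[f]$ be the push-forward by $u$ of $f\chi_\rho\,dV$, where $\chi_\rho$ is a cutoff equal to $1$ for $d\le\rho$ and to $0$ for $d\ge2\rho$. Define measures on $\Sigma$ by
\begin{gather*}
v=[|\Theta|^2],\qquad\mu=[|\Psi|^2],\qquad\bj_i=[\langle\theta^i\Theta,\Psi\rangle],\qquad\iota=\sum_i[|(1+J_i)\Theta|^2],\\
\be_{ij}=\tfrac12\big(\mu\,\delta_{ij}+[\langle\theta^j\Psi\gamma_i,\Psi\rangle]\big),\qquad W=\mu-\tr\be .
\end{gather*}
For a measure $f$ write $f_s=s^{-k}|f|(B_s(x))$. Put $v_s^*=\sup_{s\le s'\le1}(s/s')v_{s'}$. We regard $b$ as a function on $\Sigma$, and always take $b\lesssim s\le1$.

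\begin{proposition}\label{p:system}
We have $|W|\lesssim\mu$, $\mu-\frac12W\ge\frac13\mu$ and $|\bj|\lesssim\sqrt{v\mu}$. Moreover,
\begin{gather}
\dv(2\be-\mu g_o)=f^1,\qquad\dv\bj=\mu-\tfrac12W+f^2,\label{e:sys1}\\
\nabla v=2\bj+\dv f^0+f^3,\qquad|\bj(\xi)|\le\sqrt{v\big(\be(\xi,\xi)+C\alpha^{1/2}\mu\big)}+f^4\label{e:sys2}
\end{gather}
for unit vectors $\xi$, and $\be(\xi,\xi)+C\alpha^{1/2}\mu\ge0$. The following bounds hold:
\begin{gather}
v_s\lesssim b_{Cs}^4\lesssim\alpha^4,\qquad s^2\mu_s\lesssim v_{2s}+s^2\alpha^4,\label{e:basic}\\
f^1_1+f^2_s\lesssim K\alpha^4,\qquad sf^1_s\lesssim\alpha^{3.99},\label{e:err1}\\
f^0_s+sf^3_s+sf^4_s\lesssim(b/s)^{1/4}v_s^*+\alpha^{4.05}.\label{e:err2}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: the conservation laws.} Note that $\be(\xi,\xi)=\frac12[\langle(1-J_\xi)\Psi,\Psi\rangle]$ and $\mu-\frac12W=[\langle\cN\Psi,\Psi\rangle]$. So the sign statements follow from Lemma \ref{l:fine}.

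Apply \eqref{e:current} to $(\Psi\gamma_i,\Psi)$ and to $(\Theta,\Psi)$, and push forward. This gives \eqref{e:sys1}. By \eqref{e:decTheta}, the terms containing $\nabla\chi_\rho$ have density $O(\rho\alpha^{3.98})=O(\alpha^{4.2})$. Therefore
\begin{equation}\label{e:f12}
|f^1|\lesssim K[\varpi|\Psi|]+\alpha^{4.2},\qquad|f^2|\lesssim K[\varpi(|\Theta|+d|\Psi|)]+\alpha^{4.2}.
\end{equation}
The bounds on $v_s$ and $f^2_s$ follow by integrating \eqref{e:decTheta}. Testing the second equation of \eqref{e:sys1} against the square of a cutoff then bounds $\mu_s$. Cauchy--Schwarz gives $f^1_s\lesssim\alpha^{1.99}\mu_s^{1/2}+\alpha^{4.2}$.

It remains to bound $f^1_1$. For $\alpha\le t\le\rho$, consider the part of $\{d\approx t\}$ lying over the unit ball. By \eqref{e:decPsi} and $\mu_1\lesssim\alpha^4$, the $L^2$ norm of $\Psi$ there is $O((\alpha/t)^{0.9}\alpha^2+t\alpha^{1.99})$. The $L^2$ norm of $\varpi$ is $O(\alpha^2(t/\alpha)^{0.01})$. The products sum to $O(\alpha^4)$, and the region $d\le\alpha$ also contributes $O(\alpha^4)$.

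\emph{Step 2: the gradient of $v$.} Suppose first that $J_i\Theta=-\Theta$ for all $i$. Then $\theta^i\Theta=-\Theta\gamma_i$, and so
\[
\langle\theta^j\Theta\gamma_i,\Theta\rangle=\delta_{ij}|\Theta|^2,\qquad J_i(\Theta\gamma_i)=-\Theta\gamma_i,\qquad\cN(\Theta\gamma_i)=\Theta\gamma_i .
\]
The identity \eqref{e:current} for $(\Theta\gamma_i,\Theta)$ becomes $\nabla v=2\bj$. The Cauchy--Schwarz inequality for the nonnegative form $1+C\alpha^{1/2}-J_\xi$, applied to $\Theta\gamma_\xi$ and $\Psi$, gives the inequality in \eqref{e:sys2}.

In general the same computation gives \eqref{e:sys2} with $|f^0|\lesssim\sqrt{v\iota}$ and $|f^3|+f^4\lesssim\sqrt{\mu\iota}+\alpha^{4.2}$. So \eqref{e:err2} follows once we prove
\begin{equation}\label{e:iota}
\iota_s\lesssim(b/s)^{1/2}v_s^*+\alpha^{4.1}.
\end{equation}

\emph{Step 3: proof of \eqref{e:iota}.} We may assume $s\le\alpha^{0.6}$, as larger scales follow by averaging. Put $t=\sqrt{sb_s}\lesssim\alpha^{0.8}$. By \eqref{e:decTheta} and \eqref{e:basic}, the region $d\ge t$ contributes $O((b_s/t)^{1.8}v_s^*+\alpha^{4.2})$, even to $v_s$.

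For the region $d\le t$, set $\sigma=\eta-du'^i\,\eta\gamma_i$. By \eqref{e:U},
\[
|(1+J_i)\Theta|\lesssim|\nabla\sigma|+d|A|+U^{1/2}+\alpha|\nabla\eta| .
\]
We have
\[
\Delta\sigma=A*\nabla\eta+O\big(|\Psi|+s_0(1+|\nabla\eta|+d|A|)\big).
\]
The first term equals $\dv(A*\eta)$ up to $O(d)$. Also $|\eta|\lesssim d$, $\fint|\nabla\eta|^2\lesssim1$ on balls of radius at least $t$, and $\fint_{B_{s_0}}|\sigma|\lesssim\alpha^{1.49}$. On a ball of radius $t$ centered in the core, Green's formula bounds $\fint|\sigma|$, and Caccioppoli's inequality then gives
\[
\|\nabla\sigma\|_t\lesssim t\sum_{t\le s'\le s_0}\big(\|A\|_{s'}+\|\Psi\|_{s'}\big)+t\alpha^{1.49}.
\]
By \eqref{e:A}, the same bound holds for $\|dA\|_t$, where $dA$ is the product of $d$ and $A$. It holds for $\|U^{1/2}\|_t$ up to an error $t^2\alpha^{0.495}\lesssim\alpha^{2.09}$.

Now take the quadratic mean over the balls lying above $B_s(x)$. By \eqref{e:A} and \eqref{e:basic}, each scale $s'\le s$ contributes $O(t\sqrt{v^*_s}/s+\alpha^{2.2})$, and so do all larger scales together. Since $(t/s)\log(2s/t)\lesssim(b/s)^{1/4}$, this proves \eqref{e:iota}.
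\end{proof}

\subsection{The measure $v$ detects the bubbles}

\begin{lemma}\label{l:size}
For $\alpha L^{300n_0}\le S\le1$,
\[
b(x)^4\lesssim v_S(x)+(L^{-4n_0}+S^2)\alpha^4 .
\]
\end{lemma}

\begin{proof}
We may assume that the second term in \eqref{e:b} is the larger one. A near maximizer $z$ then lies within $O(\alpha L^{200n_0})$ of $x$, and it satisfies $a(z)\ge b(z)/2\gtrsim b(x)$. We recenter at $z$.

We claim that $v_{Cb}\gtrsim b^4$ for some $C$. If not, rescale by $1/b$ and pass to a limit in which $\Theta=0$. By \eqref{e:cacc} and \eqref{e:A}, $\Psi$, $A$ and $U$ also vanish in the limit. So the limit is $\RR^k\times Y$, the spinor $\psi$ is parallel, and $\nabla_a\eta=e_a\psi$ on $Y$. Then $\nabla^2|\eta|^2=2g_Y$, so $Y$ is a cone. By \eqref{e:varpi} the limit is $\cC$. This contradicts $a(z)\ge b/2$.

Let $V(s)=s^{-k}\int\phi(\dist(x,\cdot)/s)\,dv$, where $\phi$ is a standard nonincreasing cutoff. Since $\dv\bj\ge f^2$, the usual proof of the mean value inequality gives
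\[
sV'(s)\ge-C\big((b/s)^{1/4}v_s^*+\alpha^{4.05}+s^2\alpha^4\big).
\]
Integrate from $s\ge C'b$ to $S/2$, with $C'$ large. In $v_s^*$, the scales below $S/4$ are absorbed by $\sup V$. By \eqref{e:bs} and \eqref{e:basic}, the larger scales contribute $O((b/S)^{1/5}b^4)$. Hence
\[
b^4\lesssim v_S+(b/S)^{1/5}b^4+L\alpha^{4.05}+S^2\alpha^4,
\]
which proves the lemma.
\end{proof}

\section{The signed excess inequality}\label{s:signed}

\begin{theorem}[Signed excess]\label{t:signed}
Let $\gamma=1/(10n)$. For every $1$-Lipschitz function $\varphi\ge0$ supported in $B_1\subset\Sigma$,
\[
\int\varphi\,dW\le CL^{-1-\gamma}\alpha^4 .
\]
\end{theorem}

The trivial bound is $C\alpha^4$. What matters later is that $L^{-1-\gamma}$ is integrable in $L$.

\subsection{Radial quantities}\label{ss:radial}
Let $\varrho$ be the distance from $x\in\Sigma$. Let $\phi$ equal $1$ on $[0,1-\ell]$, decrease strictly on $(1-\ell,1)$, and vanish beyond $1$. In this section $\ell=1/2$. Put $\phi_*(t)=-t\phi'(t)$. With $\phi$ and $\phi_*$ evaluated at $\varrho/s$, set
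\begin{gather*}
I=s^{2-k}\!\int\phi\,d\mu,\qquad w=s^{2-k}\!\int\phi\,dW,\qquad P=I-\tfrac12w,\\
E=s^{2-k}\!\int\phi_*\,d\be(\nabla\varrho,\nabla\varrho),\qquad H=s^{2-k}\!\int\phi_*\varrho^{-2}\,dv,\qquad N=\frac IH,\qquad F=\frac PH .
\end{gather*}
Then $P\approx I$ and $|w|\lesssim I$. A dot denotes $s\,\partial_s$.

Test the two equations \eqref{e:sys1} against $\phi\varrho\nabla\varrho$ and $\phi$, and the equation in \eqref{e:sys2} against $\phi_*\varrho^{-1}\nabla\varrho$. Up to errors we get
\begin{equation}\label{e:ode}
\dot I=2E+2w,\qquad E\ge0,\qquad\dot H=2P,\qquad P\le\sqrt{EH}.
\end{equation}
Consequently, with $\cD=E/H-F^2\ge0$,
\begin{equation}\label{e:N}
\dot N=2\cD+\frac wH(2-F)=2\cD+2(F-N)(F-2).
\end{equation}
For $b\le s\le\alpha^{1/100}$, Proposition \ref{p:system} bounds the errors in the first two relations of \eqref{e:ode} by $C\alpha^{4.01}$. It bounds those in the last two by $C(b/s)^{1/4}v_s^*+C\alpha^{4.01}$.

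\subsection{A covering lemma}
The next lemma reduces the theorem to points at which $W$ is almost nonnegative at every scale. It is reminiscent of Bourgain's construction of points of bounded radial variation \cite{Bou}.

\begin{lemma}\label{l:cover}
Let $s^*=\alpha^{1/100}$. There is $C_1=C_1(n)$ such that the set
\[
G=\Big\{x\in B_1:\int_{\alpha^2}^{s^*}\frac{w_-(x,s)}{I(x,s)}\frac{ds}s\le C_1\Big\}
\]
satisfies $\int\varphi\,dW\le2W^+(G)+Cs^*\alpha^4$. Here $0/0=0$.
\end{lemma}

\begin{proof}
Let $t_j=2^{-j}s^*$ and $\varphi_0=\varphi+s^*$. We construct decreasing positive functions $\varphi_j$ on $B_2$ with $|\nabla\varphi_j|\le\varphi_j/t_j$.

Cover $B_1$ by a grid of cubes $Q$ of diameter about $t_j/10$. For each $Q$, choose $y\in\overline Q$ and $s\in[t_j,2t_j]$ which maximize $w_-(y,s)$. If this maximum is positive, subtract $c(\inf_Q\varphi_j)\phi(\dist(y,\cdot)/s)$ from $\varphi_j$. Call the result $\varphi_{j+1}$. For small $c(n)$ we have $\varphi_{j+1}\ge\frac34\varphi_j$ and $|\nabla\varphi_{j+1}|\le\frac32\varphi_j/t_j$, so the induction continues.

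For $x\in Q$ and $s\in[t_j,2t_j]$ we have $s^{k-2}I(x,s)\ge\mu(Q)$. Hence
\[
\int_{B_2}\varphi_j\,dW\le\int_{B_2}\varphi_{j+1}\,dW-c'\int_{B_1}\varphi_j\sup_{t_j\le s\le2t_j}\frac{w_-}{I}\,d\mu .
\]
Sum over $j$ until $t_j<\alpha^2$, and let $\varphi_\infty$ be the last function. Then
\[
\int_{B_2}\varphi_0\,dW\le\int_{B_1}\varphi_\infty\Big(dW^+-c'\Big(\int_{\alpha^2}^{s^*}\frac{w_-}I\frac{ds}s\Big)d\mu\Big)+Cs^*\alpha^4 .
\]
Since $W^+\lesssim\mu$, the integrand is nonpositive outside $G$ if $C_1$ is large.
\end{proof}

\subsection{Points of small frequency}

\begin{lemma}\label{l:bottom}
Let $\kappa=L^{-1}\log L$, $b=b(x)$ and $S=bL^4$. Suppose that
\[
v_S(x)\gtrsim b^4,\qquad s^2\mu_s(x)\lesssim\kappa b^4\quad\text{for }b\le s\le\tfrac12\alpha L^{300n_0}.
\]
Then
\[
b^{-k}W^+(B_b(x))\lesssim\kappa^{1+2\gamma}\sum_{b\le s\le CS}\mu_s(x)+\sum_{bL^2\le s\le1}\frac bs\,\mu_s(x)+\alpha^{4.1}.
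\]
\end{lemma}

\begin{proof}
By \eqref{e:decPsi}, the region $d\ge bL^2$ is accounted for by the last two terms. We consider $d\le bL^2$.

\emph{Step 1: the positive part of $W$.} The integrand defining $W$ is $\frac12\langle(2-k+J)\Psi,\Psi\rangle$. Suppose the left side of \eqref{e:U} vanishes at a point. In an adapted frame, $J_i$ is then conjugation by $\gamma_i$. These are commuting involutions. On even elements their common fixed space is $\mathrm{Cl}_4^0\pi\cong\mathbb H$, which is spanned by the elements $\psi q$ with $q\in\mathrm{Cl}^0_4$. On its orthogonal complement $J\le k-2$. In general, \eqref{e:U} therefore gives
\begin{equation}\label{e:alg}
\langle(2-k+J)\Psi,\Psi\rangle\lesssim|\tau|^2+U|\Psi|^2+d^2,\qquad\text{where }\tau_a(q)=\langle\psi q,\nabla_a\psi\rangle .
\end{equation}

The Laplacian of $\tau$ contains no term linear in $\nabla\psi$. Indeed, the curvature term in $\Delta\nabla_a\psi$ is $2\sum_cR_{ca}\nabla_c\psi$. The endomorphism $R_{ca}$ is skew, so it can be moved onto $\psi q$, and $R_{ca}\psi=[\nabla_c,\nabla_a]\psi$. Thus, wherever the geometry is bounded at scale $d$,
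\begin{equation}\label{e:tau}
|\Delta\tau|\lesssim|\nabla\psi||\nabla^2\psi|+1/d .
\end{equation}

\emph{Step 2: most of the core is smooth.} Divide $B_{CS}(x)$ into cubes $Q$ of side $b$. Let $\cE_Q^2$ be the mean of $b^2|A|^2+b^2|\Psi|^2+U$ on a ball of radius $R_0b$ centered in the core above $Q$, where $R_0$ is a large constant. By \eqref{e:A}, the mean of $\cE_Q^2$ over the cubes in $B_s(x)$ is $O(\kappa b^2/s^2)$. Let $\mathcal K_Q$ be the supremum of $b^2|\Rm|$ on $u'^{-1}(3Q)\cap\{d\le R_0b/2\}$.

We claim that if $v(Q)\gtrsim b^n$, $R_0$ is large and $\cE_Q$ is small, then $\mathcal K_Q\le C_2$ for some constant $C_2$. Otherwise, rescaling by $1/b$ gives a limit $\RR^k\times Y$ with $Y$ singular. The asymptotic volume ratio of $Y$ is $1/2$, and a singular point has density at most $1/2$. So the limit is $\cC$. \emph{This is where $|\Gamma|=2$ is essential.} The sections $\eta$ are locally bounded and the axis has zero capacity, so $\nabla\eta$ converges strongly in $L^2_{\rm loc}$. The limit of $\Theta$ is harmonic on the double cover. It decays away from the axis by \eqref{e:decTheta}, and hence vanishes. Since \eqref{e:decTheta} also controls the region $d\gg b$, this contradicts $v(Q)\gtrsim b^n$.

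Put $f_Q=\min\{1,(2-\mathcal K_Q/C_2)_+\}$. If $f_Q>0$ and $\cE_Q\le c$, we call $Q$ \emph{good}. By the splitting theorem and $\varepsilon$-regularity, the geometry above a fixed dilate of a good cube is bounded at scale $b$. There $b^{1+j}|\nabla^jA|\lesssim\cE_Q$, so the horizontal flows change $b^2|\Rm|$ by $O(\cE_Q)$ over a distance $b$. It follows that $|f_Q-f_{Q'}|\lesssim\cE_Q+\cE_{Q'}$ for all adjacent cubes.

The discrete Sobolev--Poincar\'e inequality shows that, on each $B_s(x)$, the function $f$ differs from its mean by $O(\kappa^{1/2})$ in the normalized $L^{2k/(k-2)}$ norm. Since $v_S\gtrsim b^4$ and $v(Q)\lesssim b^n$, we have $f=1$ on a definite proportion of the cubes in $B_S(x)$. There are $O(\log L)$ scales, so all the means exceed $1/2$. Hence the proportion of cubes in $B_s(x)$ with $f_Q=0$ is $O(\kappa^{k/(k-2)})$.

The proportion with $\cE_Q>c$ is $O(\kappa b^2/s^2)$, and it is zero unless $(s/b)^{k-2}\gtrsim1/\kappa$. We conclude that in every $B_s(x)$ with $s\le CS$,
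\begin{equation}\label{e:frac}
\text{the proportion of cubes which are not good is }O(\kappa^{k/(k-2)}).
\end{equation}

\emph{Step 3: improved energy bound.} Let $R=\kappa^{-\gamma}$. By \eqref{e:frac}, all cubes in $B_{CRb}(x)$ are good, and on them $\cE_Q\lesssim\cE:=\kappa^{1/2}R^{k/2}$. Split $D=D_H+D_V$ along the submersion $u'$. Curvature components with a horizontal index are $O(|\nabla A|)$. Hence
\[
D^2=-\sum_i\nabla_i\nabla_i+D_V^2+O(\cE)(b^{-1}\nabla+b^{-2}),
\]
where $\nabla_i$ is the derivative along the horizontal lift of $\partial_i$.

Let $\hat\mu$ be the integral of $|\Psi|^2$ over the fibers of $u'$, with the square of a cutoff at $d\approx Rb$. We have $D^2\Psi=O(1/b)$. Integrating $D_V^2$ by parts and using interior estimates, we find
\[
(Rb)^2\Delta\hat\mu\ge-C(1+\cE R^{k+2})\mu_{CRb}-C\alpha^5\ge-C(\mu_{CRb}+\alpha^5).
\]
The mean value inequality gives $\hat\mu\lesssim\mu_{CRb}+\alpha^5$ on $B_{Rb}(x)$. The region $d\gtrsim Rb$ is controlled by \eqref{e:decPsi}. Together with the hypothesis, this yields
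\begin{equation}\label{e:improved}
\mu_s(x)\lesssim\kappa^{1+2\gamma}b^2\quad(b\le s\le CS),\qquad U\lesssim\kappa^{1+2\gamma}\ \text{ above }B_b(x).
\end{equation}

\emph{Step 4: conclusion.} Cut off $\tau$ at scale $b$ near the cores above the cubes which are not good, and apply Green's formula on $B_S$ using \eqref{e:tau}. Over $B_s$, the quadratic source has integral $O(s^k\mu_{Cs}/b)$. By Cauchy--Schwarz and \eqref{e:frac}, the cutoff terms have integral $O(s^k(\kappa^{k/(k-2)}\mu_{Cs})^{1/2})$. The remaining terms are $O(1/d)$. So at a point above $B_b(x)$,
\[
|\tau|\lesssim\kappa^{1/2+\gamma}\sum_{d\le s\le CS}s^{-2}\mu_s^{1/2}+S^{-2}\mu_{CS}^{1/2}+S .
\]
Square this and integrate over $d\le bL^2$. The middle term contributes $O(L^{-8}\mu_{CS})$. The lemma follows from \eqref{e:alg} and \eqref{e:improved}.
\end{proof}

\subsection{Proof of Theorem \ref{t:signed}}\label{ss:proofsigned}

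\emph{Step 1: the set where $v$ is small.} Let $\sigma=\alpha^{1/50}$ and $t=\alpha^4L^{-n_1}$. A bar denotes mollification at scale $\sigma$. By Proposition \ref{p:system},
\[
\dv\bar\bj\ge\tfrac13\bar\mu-\overline{|f^2|},\qquad|\bar\bj|\lesssim\sqrt{\bar v\bar\mu},\qquad|\nabla\bar v|\lesssim\sqrt{\bar v\bar\mu}+\bar v+\alpha^{4.03}.
\]
In \eqref{e:f12}, use Cauchy--Schwarz for $d\le R\alpha$ and \eqref{e:decTheta} for $d\ge R\alpha$, where $R^2=\alpha^4/(\bar v+t)$. This gives $\overline{|f^2|}\lesssim\alpha^3(\bar v+t)^{1/4}$.

Test the first inequality against the square of a cutoff times $(\bar v+t)^{-\nu}$. For small $\nu=\nu(n)$, the term containing $\nabla\bar v$ is absorbed, and we get $\int(\bar v+t)^{-\nu}\bar\mu\lesssim\alpha^{4-4\nu}$. With $n_1=2/\nu$ it follows that
\begin{equation}\label{e:low}
\mu\{x\in B_1:v_{3\sigma}(x)\le t\}\lesssim L^{-2}\alpha^4 .
\end{equation}

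\emph{Step 2: the frequency at the other points of $G$.} Let $x\in G$ with $v_{3\sigma}(x)>t$. Since $H$ is almost nondecreasing, $H(6\sigma)\gtrsim t$. On the other hand $H(s^*)\lesssim\alpha^4$. As $\dot H/H\gtrsim N$ up to errors, there is a scale in $[6\sigma,s^*]$ at which $N\lesssim\kappa$.

We descend from this scale to $s_1=\alpha L^{300n_0}$. As long as $H\ge\alpha^4L^{-n_0}$ and $F\le1$, equation \eqref{e:N} gives
\[
\dot N\ge-2(w_-/I)N,
\]
up to errors whose integral is $O(L^{-2})$. Because $x\in G$, the bound $N\lesssim\kappa$ persists. So $\log H$ decreases by at most $C\kappa L=C\log L$, where $C$ does not depend on $n_0$. \emph{We fix $n_0>n_1+C+1$.} Then both conditions hold down to $s_1$. Averages of $v$ over balls are averages of $H$ over smaller scales, so Lemma \ref{l:size} gives $b(x)^4\lesssim H(s_1)$.

Below $s_1$ we use only $\dot I\ge-2w_--C\alpha^{4.01}$. This gives $I\lesssim\kappa H(s_1)$ down to scale $b$. There are $O(\log L)$ scales between $S=bL^4$ and $s_1$. So \eqref{e:ode} and \eqref{e:bs} give $H(S)\ge\frac12H(s_1)$. Since $H(S)\lesssim b^4$, the hypotheses of Lemma \ref{l:bottom} hold at $x$.

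\emph{Step 3: summation.} Cover these points by balls $B_{b(x)}(x)$ of bounded overlap, and sum Lemma \ref{l:bottom}. For fixed $s$, the sum of $b(x)^k\mu_s(x)$ over the centers with $b(x)\le s$ is $O(\alpha^4)$. The total is therefore $O((\kappa^{1+2\gamma}+L^{-2})\alpha^4\log L)$. Together with \eqref{e:low} and Lemma \ref{l:cover}, this proves the theorem.\qed

\part{Regularity of spin Einstein limits}

\section{Unique continuation}\label{s:uc}

We return to the units of Definition \ref{d:adm}. In this section $\vartheta(p)=1/2$ and $\ba(r)=\ba(p,r)$.

\subsection{The frequency at large scales}
Center the quantities of Section \ref{ss:radial} at $u(p)$, using a kernel of width $\ell$. Let $\cB(s)$ be the largest mean value of $\beta^4$ on a sphere of radius at most $s$ in $\Sigma$. Suppose that $\lambda\gtrsim\ell r$ and $\alpha^{1/100}\ell^{-10}\lesssim\omega$ on $B_s$. Summing Proposition \ref{p:system} over balls of radius $\lambda$, and using \eqref{e:hess}, \eqref{e:K} and $k\ge3$, we get for $s\ge r_1$
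\begin{equation}\label{e:global}
\begin{gathered}
H+\ell I\lesssim\cB,\qquad|\dot H-2P|+\big(P-\sqrt{E_+H}\big)_+\lesssim\omega\cB,\\
|\dot I-2E-2w|+E_-\lesssim\omega\cB/\ell .
\end{gathered}
\end{equation}
In particular $H$ is almost nondecreasing:
\begin{equation}\label{e:mono}
H(s')\le H(s)+C\cB(s)\int_{s'}^s\omega(t)\,\frac{dt}t\qquad(s'\le s).
\end{equation}
Let $\mathcal W=s^{2-k}\int\phi_*\,dW$, so that $\dot w=(2-k)w+\mathcal W$. At radii where $\lambda\approx\ell s$, Theorem \ref{t:signed} gives
\begin{equation}\label{e:Wshell}
\mathcal W\le CL^{-1-\gamma}\ell^{-2}\cB,
\end{equation}
where $L$ is evaluated at its minimum on the sphere of radius $s$.

\begin{proposition}\label{p:freq}
Let $m=10^4n$. For each $C'$ there is $\delta_1>0$ with the following property. Let $\ell_0,r_*\in(0,1]$. Suppose that $(p,1)$ is $\delta_1$-cylindrical, that $0<\ba(1)\le\delta_1\ell_0^{4m}$, and that
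\[
\ba(r)\le C'\ba(1)\Big(1+\frac{r-1}{\ell_0}\Big)^{4m}\ \text{ on }[1,100],\qquad\ba(r)\le\delta_1\ell_0^mr^{3/2}\ \text{ on }[r_*,1].
\]
Then $\ba(r)\le C(n,C',\ell_0)\,\ba(r/2)$ for $r_*\le r\le1$.
\end{proposition}

\begin{proof}
Constants may depend on $C'$. Let $N_0=1/\ell$ be a large multiple of $\ell_0^{-2}$. We choose $\delta_1$ after this multiple, and $o(1)$ refers to $\delta_1\to0$. Put $\bar s=1+3\ell_0$, $r_1=\ell r_*/100$, and
\[
\lambda=\frac{\varepsilon}{100m}\big(\max\{\ell r,r_1\}+(r-\bar s)_+\big),\qquad\beta(z)=\sup_{z'}a(z')e^{-\varepsilon d_\lambda(z,z')},
\]
where $d_\lambda$ is the distance of the metric $\lambda^{-2}g$. Up to a constant, $\beta$ obeys the upper bounds assumed for $\ba$. Hence the data are admissible, \eqref{e:global} holds for $s\le\bar s$, and $\int\omega\,ds/s=o(1)$.

On the core in $B_{\bar s}$, the functions $\varrho\circ u$ and $\dist(p,\cdot)$ differ by less than $\ell r$. To see this, push curves of $\Sigma$ into the neck. Conversely, push curves of $M$ into $M_o$, using $u$ near the core. By \eqref{e:varpi} and Lemma \ref{l:fine}, lengths change by a factor $1+O(\alpha^{1/100})$.

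\emph{Step 1: comparison of $\cB$ and $H$.} Lemma \ref{l:size}, with $S$ a small constant, gives $a^4\le Cv_\lambda+\frac12\beta^4$. Insert this into the definition of $\beta$ and absorb the last term. Bound the supremum by a sum over a net, and average over spheres. For $r_*/4\le s\le1+2\ell_0$ we obtain
\begin{equation}\label{e:BH}
N_0^{-k}\ba(s)^4\lesssim\cB(s)\lesssim\sup_{r_1\le s'\le\bar s}H(s')\min\{1,s/s'\}^{10N_0}+\ba(1)^4(s/\bar s)^{10N_0}.
\end{equation}

Let $\hat s$ maximize $H(s)s^{-2N_0}$ on $[1,\bar s]$. By \eqref{e:BH} at $s=1$ and \eqref{e:mono}, the maximum is at least $cN_0^{-k}\ba(1)^4$. As $H\lesssim\ba(1)^4$, this forces $\hat s\le1+\ell_0$. So $\dot H\le2N_0H$ at $\hat s$.

Now let $s\le\hat s$ be a radius such that
\begin{equation}\label{e:growth}
H(s')\le(s'/s)^{8N_0}H(s)\qquad\text{for }s\le s'\le\bar s .
\end{equation}
Then \eqref{e:BH} and \eqref{e:mono} give $\cB(s)\lesssim H(s)$. In particular $F(\hat s)\le N_0+1$. Moreover, \eqref{e:growth} persists as $s$ decreases, as long as $F\le3N_0$.

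\emph{Step 2: $F<3N_0$ on $[r_*/4,\hat s]$.} Otherwise there is an interval $[s_1,s_2]$ on which $\cB\lesssim H$ and $2N_0\le F\le3N_0$, with $F(s_1)=3N_0$ and $F(s_2)=2N_0$. By \eqref{e:global},
\[
\dot F\ge\frac{(k+2)w-\mathcal W}{2H}-CN_0\omega .
\]
Below, integrals are over $[s_1,s_2]$ with respect to $ds/s$. On this interval $H$ grows at least like $s^{3N_0}$. Solving the equation for $w$, and using $|w(s_1)|\lesssim N_0H(s_1)$, we get
\[
\int\frac wH\ge-C-\frac C{N_0}\int\frac{\mathcal W_-}H .
\]
The last term is absorbed by the contribution of $\mathcal W_-$ to $-\mathcal W/2H$.

Since $\beta^4\lesssim N_0^kH$, we have $L\ge L_0+\frac12N_0\log(s_2/s)$, where $1/L_0=o(1)$. So \eqref{e:Wshell} gives
\[
\int\frac{\mathcal W_+}H\lesssim N_0^2\int L^{-1-\gamma}\lesssim N_0L_0^{-\gamma}.
\]
Altogether $-N_0=F(s_2)-F(s_1)\ge-C-o(1)N_0$, which is a contradiction.

\emph{Step 3: conclusion.} By \eqref{e:BH} and \eqref{e:growth},
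\[
\ba(s')^4\lesssim N_0^k(s'/s)^{8N_0}H(s)\qquad(r_*/4\le s\le1,\ s\le s'\le\bar s).
\]
By the definition of $\beta$, $H(s)\lesssim\sup_{s\le s'\le\bar s}\ba(s')^4(s/s')^{10N_0}$. The terms with $s'\ge2s$ can be absorbed, so $H(s)\lesssim\ba(2s)^4$. Take $s=r/4$ and $s'=r$.
\end{proof}

\subsection{Doubling}
Put $\delta(r)=\frac12-\cV_p(r)+r^2$. This is nondecreasing and tends to zero with $r$.

\begin{lemma}\label{l:drift}
There are $C_0,c>0$ depending only on $n$, and constants $C_R$, with the following property. If $r,r'\in[\bar r/R,c\bar r]$ and $\bab(r)\le c$, then
\[
\bab(r')\le C_0\bab(r)+C_R\,\delta(\bar r)^c .
\]
\end{lemma}

\begin{proof}
The almost cone theorem of \cite{CC96} holds with a polynomial rate; see also \cite{HLZ}. We recall why. Normalize $\bar r=1$, and solve $\Delta f=n$ with boundary value $\dist(p,\cdot)^2/2$ on a suitable ball. Laplacian comparison gives $\int|\nabla(f-\dist^2/2)|^2\lesssim\delta$. Bochner's formula then gives $\int|\nabla^2f-g|^2\lesssim\delta^{1/2}$ on a smaller ball.

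The flow of $-\nabla f$ multiplies volume by exactly $e^{-nt}$. By the segment inequality, it multiplies distances by $e^{-t}$ up to an error whose mean over pairs of points is at most $C_R\delta^{1/4}$. Restricting it to a random net, we see that the rescaled balls about $p$ with radii in the given range are $C_R\delta^c$-close to one another.

Now apply Corollary \ref{c:smooth}(2) at scale $r$, with $\varepsilon/2$ in place of its $\delta$. Transfer its conclusion from scale $r/C$ to scale $r'$, using volume convergence. It follows that $B_{r'}(p)$ has no bubble scale between $(C_0\bab(r)+C_R\delta^c)r'$ and $r'$.
\end{proof}

\begin{theorem}[Doubling]\label{t:doubling}
If $\vartheta(p)=1/2$ and $p\in\Sorb$, then there is $C_p$ such that $0<\ba(r)\le C_p\ba(r/2)$ for all small $r$.
\end{theorem}

\begin{proof}
Positivity is Corollary \ref{c:smooth}(1). Let $C''=\max\{100,2C_0\}$, and take $\delta_1$ from Proposition \ref{p:freq} with $C'=100C''$. Small balls about $p$ are almost conical. So by Corollary \ref{c:smooth}(2) there is $\alpha_1\ll\delta_1$ such that $(p,r)$ is $\delta_1$-cylindrical whenever $r$ is small and $\bab(r)<\alpha_1$.

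We need to bound $\ba(2r_*)/\ba(r_*)$ only when $\bab(r_*)<\alpha_1$. Let $r_0$ be the first of $r_*,100r_*,100^2r_*,\dots$ with $\bab(100r_0)\le C''\bab(r_0)$. By Lemma \ref{l:drift}, this condition holds at any small $r$ with $\bab(r)<\alpha_1\le\bab(100r)$. Thus, if $r_0$ is below a fixed small radius, then $\bab(r_0)<\alpha_1$ and $\bab(r)\lesssim\alpha_1r/r_0$ on $[r_*,r_0]$. Proposition \ref{p:freq} applies at scale $r_0$ with $\ell_0=1$, and gives the bound. If $r_0=r_*$, the bound is immediate.

If no such $r_0$ exists for a sequence $r_*\to0$, then $\ba(r)\le Cr^2$ for all small $r$. After rescaling, $\ba(r)\le\nu r^2$ on $(0,200]$, with $\nu$ as small as we like. Let $1+\ell_0$ be the supremum of those $r\in(1,2]$ with $\ba(r)\ge4\nu(r-1)^{4m}$. Such radii exist because $\ba(1)>0$. By monotonicity, $\ba(1+\ell_0)=4\nu\ell_0^{4m}$.

For larger radii we have $\ba(r)\le4\nu(r-1)^{4m}$. For smaller radii,
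\[
\ba(r)\le(4\nu\ell_0^{4m})^{1/4}(\nu r^2)^{3/4}\le2\nu\ell_0^mr^{3/2}.
\]
So Proposition \ref{p:freq} applies at scale $1+\ell_0$, with $C'=2^{4m}$, for every $r_*>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uc}]
The hypothesis implies that $\vartheta(p)=1/2$ and that $\liminf_{r\to0}r^{-m}\ba(r)=0$ for every $m$. If $p$ were in $\Sorb$, Theorem \ref{t:doubling} would bound $\ba(r)$ from below by a power of $r$.
\end{proof}

\section{The dimension of the non-orbifold set}\label{s:dim}

Fix $C_*$, $r_0$ and $\delta_*$. Let $Z$ be the set of $p\in\Sorb$ such that $\vartheta(p)=1/2$, $\delta(r_0)\le\delta_*$, and $\ba(p,r)\le C_*\ba(p,r/2)$ for $r\le r_0$. In Sections \ref{ss:hom} and \ref{ss:split}, constants may depend on $C_*$.

\subsection{Most scales are homogeneous}\label{ss:hom}
At $p\in Z$ we use data in which $\lambda$ is a fixed small multiple of $r$, and $\beta$ is a function of $r$ comparable to $\ba(r)$. We use a fixed kernel. By doubling, these data are admissible on any range of scales on which $\sum\bab^{1/100}$ is small.

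Wherever $\omega$ has small integral over the smaller scales, Lemma \ref{l:size} and \eqref{e:mono} give $H\approx\ba^4$. Then $N$ and $F$ are bounded, and \eqref{e:N} holds with an error $O(\omega)$. Summing Theorem \ref{t:signed} over balls of radius $\lambda$ gives $w\le o(1)H$, that is,
\begin{equation}\label{e:FN}
F\ge N-o(1),
\end{equation}
where $o(1)$ tends to zero with the supremum of $\bab$ on the range.

We call a scale $r$ \emph{$R$-homogeneous} at $p$ if there are such data, covering $[r/R,Rr]$, with $\int_{r_1}^{Rr}\omega\,ds/s\le1/R$ and
\[
\int_{r/R}^{Rr}\big(|\cD|+(2-F)_+^2\big)\frac{ds}s\le\frac1R .
\]

\begin{lemma}\label{l:most}
Given $R$ and $\nu>0$, there is $\alpha_*>0$, independent of $r_0$ and $\delta_*$, with the following property. For every $p\in Z$, the set of $j$ such that $\bab(2^{-j})\le\alpha_*$ and $2^{-j}$ is not $R$-homogeneous has lower density at most $\nu$.
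\end{lemma}

\begin{proof}
Fix a large $T$. Let $r$ be small, with $\bab(r)=e^{-L}\le\alpha_*$. The constants $c$ below may decrease from line to line, but do not depend on $T$.

By doubling, $\bab\le e^{-L/2}$ on $[r,re^{cL}]$. Corollary \ref{c:smooth}(3) then gives $\delta(re^{cL})\le e^{-cL}$, for a smaller $c$. Iterate Lemma \ref{l:drift} with a fixed ratio, so large that the accumulated factors $C_0$ over $2TL$ units of $\log r$ are a small power of $e^L$. This shows that $\bab\le e^{-cL}$ on $[re^{-2TL},re^{cL}]$. So we have admissible data on this range, with $\omega\le e^{-cL}$ below $r$.

\emph{Case 1: $N\ge2-1/T$ on $[re^{-T},r]$.} By \eqref{e:FN}, we have $F\ge2-2/T$ and $(F-N)(F-2)\ge-C/T$. Integrating \eqref{e:N} gives $\int(|\cD|+(2-F)_+^2)\,ds/s\le C$ on this interval.

\emph{Case 2: $N(r')<2-1/T$ for some $r'\in[re^{-T},r]$.} Put $y=2-N$ and $q=2-F$, and differentiate with respect to $t=\log(r'/s)$. By \eqref{e:N},
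\[
y'=2\cD+2q^2-2yq+O(\omega)\ge-\tfrac12y^2-C\omega .
\]
Thus $1/(T+t)\le y\le2$ for $t\le TL$. Since $(\log(H/s^4))'=2q+O(\omega)$, it follows that
\[
\big(\log(yH/s^4)\big)'\ge|\cD|+q^2-C(T+t)\omega .
\]
Now $H/s^4\approx\bab^4\le1$, and at $t=0$ this is at least $e^{-4L-CT}$. Therefore $\int(|\cD|+q^2)\,ds/s\le5L$ on $[re^{-TL},r]$.

In both cases $r$ is the top of a block of logarithmic length at least $T$, on which the mean of $|\cD|+(2-F)_+^2$ is $O(1/T)$. By Chebyshev's inequality, all but a proportion $C_R/T$ of the dyadic scales in the block are $R$-homogeneous. Cover the scales with $\bab\le\alpha_*$ by successive disjoint blocks, and evaluate the density at the ends of the blocks.
\end{proof}

\subsection{Cone splitting}\label{ss:split}
Consider $R_j$-homogeneous scales $r_j$ at points $p_j\in Z$, with $R_j\to\infty$. The rescaled spaces converge to $\cC$. Rescale the measures, and normalize them by $\ba(p_j,r_j)^4$. By Proposition \ref{p:system} and Theorem \ref{t:signed}, a subsequence converges to a solution of \eqref{e:model} on $\RR^k$ with $W\le0$. The measure $v$ is nonzero and has locally bounded density.

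In the limit $\cD=0$ and $F\ge2$. Equality in the Cauchy--Schwarz inequality gives $\varrho\,\partial_\varrho v=2F(s)v$ on each shell. So $F$ is constant, and \emph{$v$ is homogeneous of degree $2F\ge4$}.

Let $a_\infty(x)$ be the supremum, over sequences $z_j\to x$, of $\limsup_j a(z_j)/\ba(p_j,r_j)$. By \eqref{e:basic} and Lemma \ref{l:size},
\begin{equation}\label{e:ainf}
a_\infty(x)^4\approx\lim_{s\to0}v_s(x).
\end{equation}
The limit exists because $v$ is subharmonic. At the origin both sides vanish, because $H\approx\ba^4$. Hence $\{a_\infty=0\}$ is a proper subset of the axis, which contains the limit of the points $p_j$ and is invariant under dilations about it. This set does not depend on the admissible data or on the spinors.

\begin{lemma}\label{l:thin}
Let $\sigma>0$. Each of the following subsets of $Z\cap B_r(p)$, for $p\in Z$ and $r\ll r_0$, can be covered by $C(n)\sigma^{1-k}$ balls of radius $\sigma r$:
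\begin{enumerate}
\item the points at which $r$ is $R$-homogeneous, if $R\ge R(\sigma,C_*)$;
\item the points at which $\bab(\cdot,r)>\alpha_*$, if $\delta_*\le\delta_*(\sigma,\alpha_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there is a sequence with $R_j\to\infty$ in which $k+1$ such points converge to affinely independent points of the axis. By doubling, their normalizations are comparable, so they define the same set $\{a_\infty=0\}$. This set is invariant under the dilations about all $k+1$ points. These generate all translations of $\RR^k$, which is impossible for a nonempty proper subset.

(2) Otherwise, as $\delta_*\to0$, we get a limit which is a cone of density $1/2$ about $k+1$ independent points. It splits $\RR^k$, so it is $\cC$. But then $\bab\to0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:main}]
Outside a set of dimension at most $n-5$, a point with $\vartheta>1/3$ is regular or has a tangent cone $\cC$. So it suffices to consider $\Sorb\cap\{\vartheta=1/2\}$.

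Fix a small dyadic $\sigma$. For each $C_*$, choose $R$ by Lemma \ref{l:thin}(1). Then choose $\alpha_*$ by Lemma \ref{l:most} with $\nu=\sigma^2$, and $\delta_*$ by Lemma \ref{l:thin}(2). By Theorem \ref{t:doubling}, countably many of the resulting sets $Z$ cover $\Sorb\cap\{\vartheta=1/2\}$.

At $p\in Z$, each scale $\sigma^j$ is of one of the two types in Lemma \ref{l:thin}, or else is exceptional. By Lemma \ref{l:most}, there are infinitely many $l$ such that at most $\sigma l$ of the first $l$ scales are exceptional. Consider the points in a bounded part of $Z$ which have a given such sequence of $l$ types. By induction on the scale, as in \cite{CN13}, they can be covered by
\[
C_Z\big(C(n)\sigma^{1-k}\big)^l\sigma^{-n\sigma l}
\]
balls of radius $\sigma^l$. There are at most $3^l$ sequences. Summing over large $l$ gives
\[
\dim_{\mathcal H}Z\le k-1+n\sigma+\frac{\log(3C(n))}{\log(1/\sigma)} .
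\]
Let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:five}]
Suppose $p\in\Sorb$, and multiply $X$ by a surface, so that $k=3$. Since $\cC$ is a tangent cone, $\bab$ takes arbitrarily small values. The blocks in the proof of Lemma \ref{l:most} then contain $R$-homogeneous scales for arbitrarily large $R$. We obtain a solution of \eqref{e:model} on $\RR^3$ with $W\le0$, in which $v$ is nonzero and homogeneous of degree $2F\ge4$.

The function $a_\infty$ is invariant along the surface factor, so it depends only on the first coordinate $x_1$. By \eqref{e:ainf}, we have $v\lesssim|x_1|^{2F}$, and $v\gtrsim|x_1|^{2F}$ on at least one side of $\{x_1=0\}$. The conditions \eqref{e:model} and $W\le0$ are convex. So by averaging over translations we get a solution which depends only on $x_1$ and obeys the same bounds.

For this solution $2\be_{11}-\mu$ is constant. The constant is zero, because $\mu_s\lesssim s^{-2}v_{2s}\to0$ at the origin. Therefore
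\[
v''=2\mu-W\ge4\be_{11}\ge(v')^2/v .
\]
Thus $\log v$ is convex on the side where $v>0$. This is incompatible with $v\to0$ as $x_1\to0$.
\end{proof}

\begin{thebibliography}{And90}
\bibitem[Alm]{Alm} F. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem[And89]{And89} M. Anderson, Ricci curvature bounds and Einstein metrics on compact manifolds, J. Amer. Math. Soc. 2 (1989).
\bibitem[And90]{And90} M. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, Invent. Math. 102 (1990).
\bibitem[BKN]{BKN} S. Bando, A. Kasue, H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, Invent. Math. 97 (1989).
\bibitem[BH]{BH} O. Biquard, H.-J. Hein, The renormalized volume of a 4-dimensional Ricci-flat ALE space, J. Differential Geom. 123 (2023).
\bibitem[B\"oh]{Boh} C. B\"ohm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, Invent. Math. 134 (1998); Non-compact cohomogeneity one Einstein manifolds, Bull. Soc. Math. France 127 (1999).
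\bibitem[Bou]{Bou} J. Bourgain, On the radial variation of bounded analytic functions on the disc, Duke Math. J. 69 (1993).
\bibitem[CC96]{CC96} J. Cheeger, T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996).
\bibitem[CC97]{CC97} J. Cheeger, T. Colding, On the structure of spaces with Ricci curvature bounded below I, II, J. Differential Geom. 46 (1997), 54 (2000).
\bibitem[CN13]{CN13} J. Cheeger, A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, Invent. Math. 191 (2013).
\bibitem[CN15]{CN15} J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).
\bibitem[CT]{CT} J. Cheeger, G. Tian, Anti-self-duality of curvature and degeneration of metrics with special holonomy, Comm. Math. Phys. 255 (2005).
\bibitem[Col]{Col} T. Colding, Ricci curvature and volume convergence, Ann. of Math. 145 (1997).
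\bibitem[Don]{Don} S. Donaldson, Adiabatic limits of co-associative Kovalev--Lefschetz fibrations, in \emph{Algebra, geometry, and physics in the 21st century}, Birkh\"auser, 2017.
\bibitem[DS]{DS} S. Donaldson, S. Sun, Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, Acta Math. 213 (2014).
\bibitem[HS]{HS} J. Hirsch, L. Spolaor, Dimension of the singular set for 2-valued stationary Lipschitz graphs, preprint.
\bibitem[HO]{HO} Y. Huang, T. Ozuch, Regularity of Einstein 5-manifolds via 4-dimensional gap theorems, arXiv:2512.21317.
\bibitem[HLZ]{HLZ} Z. Huang, B. Luo, J. Zhou, Quantitative rigidity of Ricci nonnegative manifolds via the regular Green constant, arXiv:2610.36998.
\bibitem[JN]{JN} W. Jiang, A. Naber, $L^2$ curvature bounds on manifolds with bounded Ricci curvature, Ann. of Math. 193 (2021).
\bibitem[JK]{JK} D. Joyce, S. Karigiannis, A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces, J. Differential Geom. 117 (2021).
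\bibitem[LT]{LT} C. Li, G. Tian, Orbifold regularity of weak K\"ahler--Einstein metrics, arXiv:1505.01925.
\bibitem[Nak]{Nak} H. Nakajima, Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem, Adv. Stud. Pure Math. 18-I (1990).
\bibitem[OA1]{OA1} OpenAI, Almost-everywhere regularity of stationary integral varifolds, preprint, 2026, github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, 2026, github.com/openai/math.
\bibitem[Sz\'e]{Sze} G. Sz\'ekelyhidi, Degenerations of $\mathbb C^n$ and Calabi--Yau metrics, Duke Math. J. 168 (2019).
\bibitem[Tia]{Tia} G. Tian, On Calabi's conjecture for complex surfaces with positive first Chern class, Invent. Math. 101 (1990).
\bibitem[Wit]{Wit} E. Witten, A new proof of the positive energy theorem, Comm. Math. Phys. 80 (1981).
\bibitem[Yan]{Yan} H. Yan, The order-two case of the Bando--Kasue--Nakajima conjecture, arXiv:2612.35439.
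\end{thebibliography}

\end{document}
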